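\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The DOS for Bernoulli and Poisson potentials]{Continuity of the IDOS and delocalization for operators perturbed by Bernoulli and Poisson potentials}
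\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrated density of states (IDOS) of the Landau Hamiltonian is log-H\"older continuous at every energy when the perturbation is a Poisson potential, or an alloy potential with an arbitrary bounded non-degenerate law, the Bernoulli law included. The same holds without magnetic field in every dimension. As an application, we obtain dynamical delocalization in each isolated Landau band of the alloy model, with no regularity assumption on the disorder. The method consists in discarding a controlled number of states in exchange for exponential accuracy, as happens when the basis of Laguerre functions is truncated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The purpose of this work is to show that the \emph{integrated density of states} (IDOS) of a random Schr\"odinger operator in the continuum has no jumps, even if the randomness is as singular as that of a \emph{Bernoulli} or a \emph{Poisson} potential. We treat the Landau Hamiltonian in the plane and the Laplacian in any dimension. For couplings with a regular law, continuity follows from a Wegner estimate \cite{CHK,HLMW,GKS1}. For the Laplacian with Bernoulli couplings it is known in dimension $d\leqslant3$ \cite{BKl}, and in any dimension at the energies where localization holds \cite{GK}. To our knowledge, continuity at all energies was open both in a magnetic field and for $d\geqslant4$. The magnetic case has a consequence for the quantum Hall effect: it lets us prove \emph{dynamical delocalization} for Bernoulli disorder.

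\medskip

Let us begin with the unperturbed operators. We write $H_B:=K_1^2+\dots+K_d^2$ on $L^2(\R^d)$, with $K:=-\ii\nabla-\mathbf A$, in the following two cases:
\begin{itemize}
\item[(L)] $d=2$, $B>0$ and $\mathbf A(x)=\frac B2(-x_2,x_1)$;
\item[(Z)] $d\geqslant2$, $B=0$ and $\mathbf A=0$.
\end{itemize}
In case (L) one has $[K_1,K_2]=\ii B$, and the spectrum consists of the infinitely degenerate \emph{Landau levels} $(2n+1)B$, $n\in\N_0$. The corresponding projections are denoted by $\Pi_n$.

\medskip

Next come the potentials. Let $u\geqslant0$ be a bounded, measurable and compactly supported function, which is bounded below by a positive constant near the origin. We consider $H:=H_B+V$, where $V$ is one of the following:
\begin{itemize}
\item[(A)] the \emph{alloy potential} $V(x)=\sum_{j\in\Z^d}\omega_j\,u(x-j)$, where the $\omega_j$ are independent with a common law $\nu$, which has compact support and is not a point mass;
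\item[(P)] the \emph{Poisson potential} $V(x)=\sum_p u(x-p)$, where $p$ runs over a Poisson process of intensity $\varrho>0$.
\end{itemize}
Let $\chi_x$ be the characteristic function of the unit cube centered at $x\in\Z^d$. The \emph{density of states} (DOS) is the measure
\[
\mu_H(I)\;:=\;\E\big[\Tr\big(\chi_0\,\one_I(H)\,\chi_0\big)\big]\;,
\]
that is, the trace per unit volume of the spectral projection $\one_I(H)$. The IDOS is its distribution function. Our first main result concerns the magnetic case.

\begin{theorem}\label{theo:landau}
Consider case {\rm(L)} with a potential of type {\rm(A)} or {\rm(P)}. For every $E_0>0$ and $\kappa<\frac14$ there is a constant $C$ such that
\begin{equation}\label{eq:main}
\mu_H\big([E-\varepsilon,E+\varepsilon]\big)\;\leqslant\;\frac{C}{|\log\varepsilon|^{\kappa}}\;,\qquad |E|\leqslant E_0\;,\quad 0<\varepsilon\leqslant\tfrac12\;.
\end{equation}
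In particular the IDOS is continuous, and any fixed energy is almost surely not an eigenvalue of $H$.
\end{theorem}

\noindent
There is no restriction on the field, on the strength of the disorder, or on the size of the support of $u$. The statement is false for $V=0$. It is also false for point impurities in a strong field, which can leave the Landau levels infinitely degenerate \cite{DMP}. Therefore no argument that applies to all ergodic potentials can prove it.

\medskip

A simpler version of the proof works without magnetic field.

\begin{theorem}\label{theo:zero}
Consider case {\rm(Z)}, in any dimension $d\geqslant 2$, with a potential of type {\rm(A)} or {\rm(P)}. Then \eqref{eq:main} holds for every $\kappa<\frac{d}{2d+4}$.
\end{theorem}

\noindent
The continuity of the IDOS in the continuum is one of the problems in Simon's list \cite{Si}. Bourgain and Klein \cite{BKl} solved it for all bounded potentials when $d\leqslant3$, with $\kappa=\frac14$ for $d=2$ and $\kappa=\frac18$ for $d=3$. Theorem \ref{theo:zero} removes the restriction on the dimension for the two standard models of singular disorder.

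\medskip

To state the last result we return to case (L), with a potential of type (A). Assume the \emph{disjoint bands condition}: almost surely
\begin{equation}\label{eq:bands}
v_-\leqslant V\leqslant v_+\;,\qquad v_+-v_-<2B\;.
\end{equation}
The spectrum of $H$ is then contained in the union of the disjoint intervals $\mathcal B_n:=(2n+1)B+[v_-,v_+]$. Transport in the $n$-th band is measured by the moments
\[
\mathcal M_{n,p}(T)\;:=\;\frac1T\int_0^\infty\dd t\;\e^{-t/T}\;\E\Big[\big\|\langle X\rangle^{\frac p2}\,\e^{-\ii tH}\,\one_{\mathcal B_n}(H)\,\chi_0\big\|_2^2\Big]\;,
\]
where $X$ is the position operator and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\begin{theorem}\label{theo:deloc}
Assume {\rm(L)}, {\rm(A)} and \eqref{eq:bands}. For every $n\in\N_0$ the mean square displacement diverges:
\[
\lim_{T\to\infty}\mathcal M_{n,2}(T)\;=\;+\infty\;.
\]
Moreover $\limsup_{T\to\infty}(\log T)^{-\alpha}\mathcal M_{n,p}(T)=+\infty$ if $p>2$ and $0\leqslant\alpha<\frac{p-2}{8}$.
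\end{theorem}

\noindent
Dynamical delocalization in Landau bands was first proved by Germinet, Klein and Schenker \cite{GKS1}. Their proof rests on a Wegner estimate at all energies and assumes that $\nu$ has a bounded density. It gives the lower bound $T^{p/4-6}$, which is much faster than ours for large $p$ and is void for $p\leqslant24$. The divergence of a localization length is studied in \cite{BES,GKS2}. On the lattice the IDOS is always continuous \cite{CS}, so the obstacle addressed here does not arise; see \cite{PRR} for recent results in that setting.

\medskip

Let us describe the method, starting with an analogy. Belmonte and De~Nittis \cite{BD} compute the trace per unit volume of perturbed magnetic operators by truncating the basis of Laguerre functions, instead of truncating space. Their key tool is a scaling limit, which extends one in \cite{HLW}: the first $N$ Laguerre functions of a Landau level fill a disc of area $2\pi N/B$, with errors that are exponentially small in $N$ away from its boundary. We read this as an exchange. \emph{Discarding a number of states proportional to the area of a disc makes the remaining states exponentially small, in that area, well inside the disc.} Our method resembles this exchange.

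Proposition \ref{prop:codim} makes the same exchange possible for the spectral subspaces of the \emph{perturbed} operator. We apply it in a shell of width $w$ around a ball of radius $L$. At a cost of about $w/L$ in the trace per unit volume, the ball is decoupled from its exterior with accuracy $\e^{-cw^2}$ in case (L), and $\e^{-cw}$ in case (Z). Inside the ball, singular randomness spreads each eigenvalue over a range of roughly $\e^{-L}$ in case (L), and $\e^{-L^{2/3}}$ in case (Z). In both cases one can choose $w\ll L$ so that the decoupling error is the smaller quantity.

\medskip

Several ingredients are borrowed. Imposing linear conditions on a spectral subspace to make its elements small is the strategy of \cite{BKl}, where the conditions are imposed at the points of a grid filling the volume. Combining unique continuation with an anti-concentration bound is due to Bourgain and Kenig \cite{BKe}; we obtain anti-concentration by a coupling, in the manner of \cite{Ch}. Weighted estimates for the Cauchy--Riemann operator go back to Carleman, and are used for second order equations in \cite{DF}. Theorem \ref{theo:deloc} follows the principle of \cite{BES} that the Hall index is constant where a localization length is finite. We implement it with a local Bott index, of the kind used in \cite{HL}.

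Our results do not cover general ergodic potentials, single-site potentials that change sign, or magnetic fields in dimension $d\geqslant3$.

\section{The perturbed operators}\label{sec:operators}

This section fixes the notation and collects some standard bounds. To treat the two cases together we set
\[
(a,b):=(2,2)\ \text{ in case (L)}\;,\qquad (a,b):=\big(1,\tfrac43\big)\ \text{ in case (Z)}\;.
\]
We fix $E_0>0$, and $M_0\geqslant0$ such that $V\geqslant-M_0$. We also fix $r_0\in(0,\frac1{24}]$ such that $u$ is bounded below by a positive constant on the ball $\mathsf B(0,r_0)$. The constants $C,c>0$ may depend on the model and on $E_0$. The norm of $L^2(U)$ is written $\|\cdot\|_U$, and $\|\cdot\|_1$ is the trace norm.

\medskip

Let $W\geqslant-M_0$ be locally bounded. The diamagnetic inequality (see \cite{BHL}) gives
\begin{equation}\label{eq:heat}
\big|\e^{-t(H_B+W)}(x,y)\big|\;\leqslant\;\e^{tM_0}(4\pi t)^{-\frac d2}\,\e^{-\frac{|x-y|^2}{4t}}\;.
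\end{equation}
This holds for any smooth vector potential, and also with Dirichlet conditions on an open set.

\begin{lemma}\label{lem:basic}
{\rm(i)} If $W\geqslant-M_0$ is locally bounded, then
$\|\chi_x\one_{(-\infty,E_0+1]}(H_B+W)\|_1\leqslant C$ for all $x\in\Z^d$.

{\rm(ii)} Let $W\geqslant-M$ be locally bounded, with $M\geqslant1$. Let $\theta$ be a smooth real function with $\supp\nabla\theta$ compact, and let $U$ be the $r$-neighborhood of $\supp\nabla\theta$. Then for $\psi\in H^2_{\rm loc}$
\begin{equation}\label{eq:interior}
\big\|[H_B,\theta]\psi\big\|\;\leqslant\;C\Big(\sqrt M\,\|\psi\|_U+\|(H_B+W)\psi\|_U\Big)\;,
\end{equation}
where $C$ depends only on $r$, $\|\nabla\theta\|_\infty$ and $\|\Delta\theta\|_\infty$.
\end{lemma}

\proof
(i) Put $S:=\e^{-(H_B+W)}$. By \eqref{eq:heat}, the operators $\chi_xS\langle X-x\rangle^d$ and $\langle X-x\rangle^{-d}S$ have uniformly bounded Hilbert--Schmidt norms. Hence $\|\chi_xS^2\|_1\leqslant C$, which implies the claim.

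(ii) Let $0\leqslant\xi\leqslant1$ be supported in $U$, equal to $1$ on $\supp\nabla\theta$, and such that $|\nabla\xi|\leqslant2/r$. The identity
\[
\|K(\xi\psi)\|^2\;=\;{\rm Re}\,\langle\xi^2\psi,(H_B+W)\psi\rangle+\big\||\nabla\xi|\psi\big\|^2-\langle\xi\psi,W\xi\psi\rangle
\]
bounds $\|K(\xi\psi)\|$ by the right-hand side of \eqref{eq:interior}. It remains to use $[H_B,\theta]=-2\ii\nabla\theta\cdot K-\Delta\theta$.
\qed

\medskip

We confine the particle by a wall of finite height. Let $\Lambda:=\mathsf B(0,2L)$ with $L\geqslant8$, let $\Gamma:=2(E_0+1+M_0)$, and define on $L^2(\R^d)$
\[
H_L(W)\;:=\;H_B+W\one_\Lambda+\Gamma\one_{\Lambda^c}\;.
\]
The spectrum of $H_L(W)$ below $\Gamma$ is discrete. We denote its min-max values by $\lambda_1(W)\leqslant\lambda_2(W)\leqslant\dots$

\begin{lemma}\label{lem:wall}
Let $W\geqslant-M_0$ be locally bounded. Every normalized eigenfunction $\psi$ of $H_L(W)$ with eigenvalue at most $E_0+1$ satisfies $\|\psi\|_\Lambda^2\geqslant\frac12$. There are at most $CL^d$ such eigenvalues, counted with multiplicity.
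\end{lemma}

\proof
The first claim follows from $\Gamma\|\psi\|_{\Lambda^c}^2-M_0\leqslant E_0+1$. The number of eigenvalues is therefore at most $2\Tr\big(\one_\Lambda\one_{(-\infty,E_0+1]}(H_L(W))\one_\Lambda\big)$, and Lemma \ref{lem:basic} (i) applies.
\qed

\section{The weighted estimates}\label{sec:weighted}

In this section we prove the two deterministic estimates on which the argument rests. In case (L) both come from one identity. Let $K_\pm:=K_1\pm\ii K_2$, so that $H_B=K_-K_++B$. For a smooth real function $\phi$ put
\[
\Xi^\pm\;:=\;(K_1\mp\partial_2\phi\,,\;K_2\pm\partial_1\phi)\;.
\]
These are magnetic gradients with smooth real vector potentials, and
\[
\e^{\phi}K_\pm\e^{-\phi}=\Xi^\pm_1\pm\ii\,\Xi^\pm_2\;,\qquad[\Xi_1^\pm,\Xi_2^\pm]=\ii(B\mp\Delta\phi)\;.
\]
Expanding the square, one obtains for compactly supported $f\in H^1(\R^2)$
\begin{equation}\label{eq:identity}
\|\e^\phi K_\pm f\|^2\;=\;\|\Xi^\pm(\e^\phi f)\|^2+\int_{\R^2}\dd x\;(\Delta\phi\mp B)\,|\e^\phi f|^2\;.
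\end{equation}
Here $\phi$ only needs to be smooth near $\supp f$. The point is that $\Delta\phi$ appears as a potential, while $|\nabla\phi|^2$ does not.

\begin{proposition}[Weighted estimate in finite codimension]\label{prop:codim}
Let $U\subset\R^d$ be open and bounded, and let $|W|\leqslant M$ on $U$, with $M\geqslant1$. Let $\phi$ be a smooth real function with $|\Delta\phi|\leqslant1$ in case {\rm(L)}, and $|\nabla\phi|\leqslant1$ in case {\rm(Z)}. There are at most $CM^{d/2}|U|$ continuous linear functionals on $H^1_0(U)$ such that
\[
\|\e^\phi f\|\;\leqslant\;\|\e^\phi(H_B+W)f\|
\]
for every $f\in H^2(\R^d)$ with compact support in $U$ on which they vanish.
\end{proposition}

\proof
Let $\Xi$ be a magnetic gradient with a smooth vector potential, and let $t>0$. By \eqref{eq:heat} at time $1/t$, the Dirichlet realization of $\Xi^2$ on $U$ has at most $Ct^{d/2}|U|$ eigenvalues below $t$. The constant does not depend on the vector potential. If $g\in H_0^1(U)$ is orthogonal to the corresponding eigenfunctions, then $\|\Xi g\|^2\geqslant t\|g\|^2$.

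In case (Z) take $t=M+2$, and impose these conditions on $g=\e^\phi f$ with $\Xi=-\ii\nabla$. Then
\[
{\rm Re}\,\langle g,\e^\phi(-\Delta+W)f\rangle\;=\;\|\nabla g\|^2+\langle g,(W-|\nabla\phi|^2)g\rangle\;\geqslant\;\|g\|^2\;.
\]
In case (L) take $t=M+2B+2$. Impose the conditions on $\e^\phi f$ with $\Xi^+$, and on $\e^\phi K_+f$ with $\Xi^-$. Two applications of \eqref{eq:identity} give
\[
\|\e^\phi K_-K_+f\|\;\geqslant\;(M+B+1)\,\|\e^\phi f\|\;.
\]
Since $H_B+W=K_-K_++B+W$, the claim follows.
\qed

\begin{remark}
A weight with $|\Delta\phi|\leqslant1$ can rise by $cw^2$ across a region of width $w$. For a disc, Proposition \ref{prop:codim} therefore trades $Cw^2$ conditions for a factor $\e^{-cw^2}$. This is the behavior of the Laguerre functions described in Section \ref{sec:intro}, now with an arbitrary bounded potential.\hfill$\blacktriangleleft$
\end{remark}

The second estimate is a lower bound. In case (Z) we use the following result of Bourgain and Klein \cite[Section 3]{BKl}, which is based on \cite{BKe}. Let $\psi\in H^2(\R^d)$ be a real solution of $(-\Delta+W)\psi=0$, with $W$ real and $|W|\leqslant M$. Let $\Theta$ be a bounded set with $\|\psi\|_\Theta>0$ and ${\rm dist}(p,\Theta)\geqslant1$, and put $Q:=\sup_{y\in\Theta}|y-p|$. Then, for $r_0\leqslant\frac1{24}$ and some $m=m(d)$,
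\begin{equation}\label{eq:BK}
\|\psi\|^2_{\mathsf B(p,r_0)}\;\geqslant\;\Big(\frac{r_0}{Q}\Big)^{m(1+M^{2/3})\left(Q^{4/3}+\log\frac{\|\psi\|}{\|\psi\|_\Theta}\right)}\|\psi\|_\Theta^2\;.
\end{equation}

\begin{proposition}[Unique continuation]\label{prop:UC}
Let $\psi$ be a normalized solution of $(H_B+W)\psi=0$, with $W$ real, $|W|\leqslant M$ and $M\geqslant1$. Let $\Theta\subset\{1\leqslant|x-p|\leqslant R\}$ be a unit cube with $\|\psi\|_\Theta\geqslant\e^{-R}$. If $R$ is large enough, independently of $M$, then
\[
\|\psi\|^2_{\mathsf B(p,r_0)}\;\geqslant\;\exp\big(-CMR^b\log R\big)\;.
\]
\end{proposition}

\proof
In case (Z), apply \eqref{eq:BK} to the real or to the imaginary part of $\psi$, whichever has the larger norm on $\Theta$.

In case (L) let $r:=|x-p|$ and
\[
\phi:=-\tau\log r+\gamma r^2\;,\qquad4\gamma:=M+2B+1\;,\qquad\tau:=32\gamma R^2\;.
\]
For $r>0$ one has $\Delta\phi=4\gamma$. We apply \eqref{eq:identity} twice, dropping the first term on its right-hand side. This gives $\|\e^\phi K_-K_+f\|\geqslant(4\gamma-B)\|\e^\phi f\|$, and so
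\[
\|\e^\phi f\|\;\leqslant\;\|\e^\phi(H_B+W)f\|
\]
for all $f\in H^2$ with compact support away from $p$.

Take $f=\zeta\psi$, where $\zeta=1$ for $r_0/2\leqslant r\leqslant3R$ and $\zeta=0$ outside $r_0/4\leqslant r\leqslant3R+1$. The weight is decreasing for $r\leqslant4R$. Using \eqref{eq:interior} on each of the two transition regions of $\zeta$, we get
\[
\e^{\phi(R)}\|\psi\|_\Theta\;\leqslant\;C\sqrt M\Big(\e^{\phi(r_0/4)}\|\psi\|_{\mathsf B(p,r_0)}+\e^{\phi(3R)}\Big)\;.
\]
Now $\phi(R)-\phi(3R)=\tau\log3-8\gamma R^2\geqslant MR^2$. For large $R$ the last term is therefore at most half of the left-hand side. Since $\phi(r_0/4)-\phi(R)\leqslant\tau\log(4R/r_0)$, the proof is complete.
\qed

\section{Relation with the confined operator}\label{sec:confined}

We now compare the spectral projections of $H$ with those of $H_L(V)$ on exponentially short energy intervals. No randomness is involved.

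\begin{proposition}\label{prop:comparison}
There is $c_0>0$ with the following property. Let $V\geqslant-M_0$ be locally bounded, with $|V|\leqslant M$ on $\Lambda$ and $M\geqslant1$. Let $|E|\leqslant E_0$, $4\leqslant w\leqslant L/2$ and $h:=c_0w^a$. Put
\[
I:=[E-\e^{-h},E+\e^{-h}]\;,\qquad I':=[E-\e^{-h/2},E+\e^{-h/2}]\;.
\]
Then
\[
\Tr\big(\one_{\mathsf B(0,L)}\one_I(H)\one_{\mathsf B(0,L)}\big)\;\leqslant\;\Tr\one_{I'}\big(H_L(V)\big)+CM^{\frac d2}wL^{d-1}+CL^d\e^{-\frac h2}\;.
\]
\end{proposition}

\proof
Write $\rho(x):=\big||x|-L\big|$. Fix $0\leqslant q\leqslant1$ in $C_c^\infty(-1,1)$, with $q=1$ on $[-\frac12,\frac12]$, and define
\[
\phi(x)\;:=\;h\,q\Big(\frac{|x|-L}{w}\Big)\;.
\]
Then $|\nabla\phi|\leqslant Ch/w$ and $|\Delta\phi|\leqslant Ch/w^2$. For $c_0$ small, $\phi$ satisfies the hypothesis of Proposition \ref{prop:codim}. We apply that proposition with $W=V-E$ and $U:=\{\rho<w+2\}\subset\Lambda$.

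Let $\zeta$ be a smooth cutoff, with uniformly bounded derivatives, which equals $1$ on $\{\rho\leqslant w\}$ and is supported in $\{\rho\leqslant w+1\}$. Put $P:=\one_I(H)$. For $\psi\in\Ran P$ one has
\[
\|(H-E)\psi\|\leqslant\e^{-h}\|\psi\|\;,\qquad\|K\psi\|\leqslant C\|\psi\|\;,\qquad\zeta\psi\in H^2\;.
\]
The $\psi\in\Ran P$ for which $\zeta\psi$ satisfies the linear conditions form a closed subspace. Its projection $P_0$ obeys
\begin{equation}\label{eq:rank}
{\rm rank}(P-P_0)\;\leqslant\;CM^{\frac d2}wL^{d-1}\;.
\end{equation}
The weight vanishes on $\supp\nabla\zeta$ and is at most $h$ everywhere. So for $\psi\in\Ran P_0$
\[
\|\e^\phi\zeta\psi\|\;\leqslant\;\|[H_B,\zeta]\psi\|+\e^h\|(H-E)\psi\|\;\leqslant\;C\|\psi\|\;.
\]
Since $\phi=h$ on $\{\rho\leqslant2\}$, it follows that $\|\psi\|_{\{\rho\leqslant2\}}\leqslant C\e^{-h}\|\psi\|$.

Let $0\leqslant\theta\leqslant1$ be a smooth cutoff, again with uniformly bounded derivatives, which equals $1$ on $\mathsf B(0,L)$ and is supported in $\{|x|\leqslant L+1\}$. On its support the operators $H$ and $H_L(V)$ have the same potential. We apply \eqref{eq:interior} with $r=1$, using only $V-E\geqslant-M_0-E_0$, and obtain
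\[
\|(H_L(V)-E)\,\theta P_0\|\;\leqslant\;C\e^{-h}\;.
\]
With $P':=\one_{I'}(H_L(V))$, the spectral theorem gives $\|(1-P')\theta P_0\|\leqslant C\e^{-h/2}$. By Lemma \ref{lem:basic} (i) one also has $\|P_0\theta\|_1\leqslant CL^d$. Therefore
\[
\Tr(\theta P_0\theta)\;=\;\Tr(P'\theta P_0\theta)+\Tr\big((1-P')\theta P_0\cdot P_0\theta\big)\;\leqslant\;\Tr P'+CL^d\e^{-\frac h2}\;.
\]
Finally $\Tr(\theta P\theta)\leqslant\Tr(\theta P_0\theta)+{\rm rank}(P-P_0)$, and \eqref{eq:rank} completes the proof.
\qed

\section{The regularity of the DOS}\label{sec:DOS}

Randomness enters through the next lemma. It says that one can add a sparse set of impurities without changing the law of the potential very much. The elementary proof is given in Appendix \ref{app:coupling}.

\begin{lemma}\label{lem:coupling}
Let $V$ be of type {\rm(A)} or {\rm(P)}, let $s\in(0,1)$, and let $L$ be large. On an enlarged probability space there are a potential $V'\geqslant V$ and a random set $\mathcal S\subset\R^d$ such that:
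\begin{itemize}
\item[(i)] the total variation distance between the laws of $V\one_\Lambda$ and $V'\one_\Lambda$ is at most $CsL^{d/2}$;
\item[(ii)] $V'-V\geqslant c$ on $\mathsf B(p,r_0)$ for every $p\in\mathcal S$;
\item[(iii)] a given ball of radius $r\geqslant2\sqrt d$ misses $\mathcal S$ with probability at most $\e^{-csr^d}$;
\item[(iv)] with probability at least $1-1/L$, both $|V|$ and $|V'|$ are at most $\log^2L$ on $\Lambda$.
\end{itemize}
\end{lemma}

From this we derive a weak form of the Wegner estimate. It does not exclude eigenvalues in a short interval. It only shows that their number per unit volume is small when $R\gg\sqrt L$, and this is all that the DOS requires.

\begin{proposition}\label{prop:wegner}
Let $L$ be large, $\log^3L\leqslant R\leqslant L$ and $\delta:=\exp(-R^b\log^4L)$. Then for $|E|\leqslant E_0$
\[
\frac1{L^d}\,\E\big[\Tr\one_{[E-\delta,E+\delta]}(H_L(V))\big]\;\leqslant\;C\,\frac{L^{d/2}\log^2L}{R^d}+\frac CL\;.
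\]
\end{proposition}

\proof
We use Lemma \ref{lem:coupling} with $s:=R^{-d}\log^2L$. For each unit lattice cube $\Theta$ meeting $\Lambda$, choose a ball of radius $R/10$ which is contained in $\mathsf B(0,2L-1)$ and is centered at distance $R/2$ from the center of $\Theta$. Let $\mathcal G$ be the event that all these balls meet $\mathcal S$ and that the bounds in (iv) hold. By (iii) and (iv),
\[
\PP(\mathcal G^c)\;\leqslant\;CL^d\e^{-c\log^2L}+\frac1L\;\leqslant\;\frac2L\;.
\]

Assume that $\mathcal G$ occurs, and put $V_t:=V+t(V'-V)$ for $t\in[0,1]$. Let $\psi$ be a normalized eigenfunction of $H_L(V_t)$ with eigenvalue at most $E_0+1$. By Lemma \ref{lem:wall}, some cube $\Theta$ meeting $\Lambda$ satisfies $\|\psi\|_\Theta^2\geqslant cL^{-d}\geqslant\e^{-2R}$. The ball chosen for $\Theta$ contains a point $p\in\mathcal S$. For this point $\mathsf B(p,r_0)\subset\Lambda$ and $\Theta\subset\{1\leqslant|x-p|\leqslant R\}$. Proposition \ref{prop:UC}, with $M=C\log^2L$, yields
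\[
\langle\psi,(V'-V)\one_\Lambda\psi\rangle\;\geqslant\;c\exp\big(-CR^b\log^3L\big)\;\geqslant\;3\delta\;.
\]
The function $t\mapsto\lambda_i(V_t)$ is Lipschitz and non-decreasing. As long as it does not exceed $E_0+1$, first order perturbation theory shows that its derivative is at least $3\delta$ almost everywhere. Hence, on $\mathcal G$,
\[
\lambda_i(V)\geqslant E-\delta\quad\Longrightarrow\quad\lambda_i(V')>E+\delta\;.
\]
Together with (i), this gives
\[
\begin{aligned}
\PP\big(\lambda_i(V)\geqslant E-\delta\big)\;&\leqslant\;\PP\big(\lambda_i(V')>E+\delta\big)+\frac2L\\
&\leqslant\;\PP\big(\lambda_i(V)>E+\delta\big)+CsL^{\frac d2}+\frac2L\;.
\end{aligned}
\]
Thus each $\lambda_i(V)$ lies in $[E-\delta,E+\delta]$ with probability at most $CsL^{d/2}+2/L$. By Lemma \ref{lem:wall}, only the indices $i\leqslant CL^d$ can contribute to the trace.
\qed

\medskip

We can now prove the first two theorems of the introduction.

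\proof[Proof of Theorems \ref{theo:landau} and \ref{theo:zero}]
Define
\[
\kappa_0\;:=\;\frac{d}{d+2}\Big(\frac2b-\frac1a\Big)\;.
\]
This equals $\frac14$ in case (L), and $\frac d{2d+4}$ in case (Z). By Lemma \ref{lem:basic} (i) it is enough to consider small $\varepsilon$. Put $h:=|\log\varepsilon|$ and choose
\[
w:=\Big(\frac h{c_0}\Big)^{\frac1a}\;,\qquad L:=h^{\kappa_0+\frac1a}\;,\qquad R:=\Big(\frac{h}{2\log^4L}\Big)^{\frac1b}\;.
\]
For large $h$ one has $4\leqslant w\leqslant L/2$ and $\log^3L\leqslant R\leqslant L$. The number $\delta$ of Proposition \ref{prop:wegner} equals $\e^{-h/2}$.

Let $I:=[E-\varepsilon,E+\varepsilon]$. By stationarity, the expectation of the left-hand side in Proposition \ref{prop:comparison} is at least $cL^d\mu_H(I)$. We apply that proposition with $M=\log^2L$ on the event that $|V|\leqslant M$ on $\Lambda$. The complementary event has probability at most $1/L$, and there we bound the trace by $CL^d$. Proposition \ref{prop:wegner} then gives
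\[
\mu_H(I)\;\leqslant\;C(\log h)^C\Big(\frac wL+L^{\frac d2}h^{-\frac db}\Big)+\frac CL+C\e^{-\frac h2}\;.
\]
By the definition of $\kappa_0$, both terms in the parentheses are of order $h^{-\kappa_0}$. This proves \eqref{eq:main} for every $\kappa<\kappa_0$.

In particular $\mu_H(\{E\})=0$. Hence almost surely $\one_{\{E\}}(H)\chi_x=0$ for all $x$, and $E$ is not an eigenvalue.
\qed

\section{Relation with the transport}\label{sec:transport}

In this section we prove Theorem \ref{theo:deloc}, so we assume (L), (A) and \eqref{eq:bands}. Fix $n$, take $E_0$ so large that $\mathcal B_n\subset(-E_0,E_0)$, and write
\[
Y:=\one_{\mathcal B_n}(H)\;,\qquad Y_t:=\e^{-\ii tH}Y\;,\qquad P_E:=\one_{\mathcal B_n\cap(-\infty,E]}(H)\;.
\]

We first introduce a local index. Let $\mathbf n:\R^2\to\mathbb S^2$ be a smooth map of degree one, equal to a constant $\mathbf n_\infty$ outside the unit disc. With the Pauli matrices $\boldsymbol\sigma$, put
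\[
e_\infty:=\tfrac12(1+\mathbf n_\infty\cdot\boldsymbol\sigma)\;,\qquad\mathbf m:=\tfrac12(\mathbf n-\mathbf n_\infty)\;,\qquad g_{R,y}(x):=\mathbf m\Big(\frac{x-y}R\Big)\cdot\boldsymbol\sigma\;.
\]
Each $g=g_{R,y}$ acts on $L^2(\R^2)\otimes\C^2$. It has norm at most $1$, and $e_\infty+g$ is a projection.

Let $P$ be a projection on $L^2(\R^2)$ such that all the $\chi_xP$ are trace class, and let $P^\perp:=1-P$. The operator $F:=e_\infty+PgP$ satisfies
\begin{equation}\label{eq:F}
0\leqslant F\leqslant1\;,\qquad F-F^2=(P^\perp gP)^*(P^\perp gP)\;.
\end{equation}
Since $F-e_\infty$ is trace class, so is $\one_{(1/2,\infty)}(F)-e_\infty$, by the Riesz formula. The trace of a trace class difference of projections is an integer \cite{ASS}. We define
\[
\Ind(P,g)\;:=\;\Tr\big(\one_{(1/2,\infty)}(F)-e_\infty\big)\;\in\;\Z\;.
\]
We call the pair $(P,g)$ \emph{regular} if $\|P^\perp gP\|\leqslant\frac14$. The following standard properties are proved in Appendix \ref{app:index}.

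\begin{lemma}\label{lem:index}
{\rm(i)} If $(P,g)$ is regular and $\|PgP-P'g'P'\|\leqslant\frac14$, then $\Ind(P,g)=\Ind(P',g')$.

{\rm(ii)} Almost surely $\|[Y,g_{R,y}]\|\leqslant C/R$ for $R\geqslant1$. Moreover $\Ind(Y,g_{R,0})=-1$ for all $R$ above a non-random threshold.
\end{lemma}

The failure of regularity is controlled by the tail of the wave packet and by the modulus of continuity of the IDOS, namely by
\[
\begin{aligned}
\Theta_T(r)\;&:=\;\frac1T\int_0^\infty\dd t\;\e^{-t/T}\sum_{x\in\Z^2,\;|x|\geqslant r}\E\big[\|\chi_xY_t\chi_0\|_2^2\big]\;,\\
\varpi(s)\;&:=\;\sup_{E\in\R}\;\mu_H\big([E,E+s]\cap\mathcal B_n\big)\;.
\end{aligned}
\]

\begin{lemma}\label{lem:regular}
There is $\eta>0$ such that, for all large $R$ and all $E$ and $y$,
\[
\PP\big((P_E,g_{R,y})\text{ is not regular}\big)\;\leqslant\;C\,\mathcal D(R)\;,
\]
where
\[
\mathcal D(R)\;:=\;\inf_{T\geqslant1}\;R^2\big(\Theta_T(\eta R)+\varpi(32/T)\big)\;.
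\]
\end{lemma}

\proof
Fix $T\geqslant1$, and write $P=P_E$ and $g=g_{R,y}$. Consider the time average
\[
Z\;:=\;\frac1T\int_0^\infty\dd t\;\e^{-t/T}\,Y_t\,g\,Y_t^*\;.
\]
Since $Y_tgY_t^*=gY+[Y_t,g]Y_t^*$, one has
\begin{equation}\label{eq:split}
\|P^\perp gP\|\;\leqslant\;2\|[Y,g]\|+\|(Y-P)ZP\|+\frac1T\int_0^\infty\dd t\;\e^{-t/T}\,\|[Y_t,g]\|\;.
\end{equation}
The first term is at most $C/R$.

For the second term, write $Y-P=Q_1+Q_2$, where $Q_1$ is the spectral projection for $\mathcal B_n\cap(E,E+32/T]$. Then $\|Q_1ZP\|\leqslant\|Q_1g\|_2$, and
\[
\E\big[\|Q_1g\|_2^2\big]\;\leqslant\;CR^2\varpi(32/T)\;.
\]
An integration by parts gives $Z+\ii T[H,Z]=YgY$. The ranges of $Q_2$ and $P$ are separated in energy by $32/T$, so this equation is solved by
\[
Q_2ZP\;=\;\frac1{\ii T}\int_0^\infty\dd s\;\e^{-s(H-\ii/T)}Q_2\,g\,P\e^{sH}\;.
\]
Hence $\|Q_2ZP\|\leqslant\frac1{32}$.

For the third term, fix $0\leqslant k\leqslant1$ in $C_c^\infty(\R^2)$ with $k=1$ on $\mathsf B(0,2)$. Let $Y_t^\flat$ be the operator with kernel $k\big(\frac{x-x'}{\eta R}\big)Y_t(x,x')$. Multiplying a kernel by a function of $x-x'$ multiplies the operator norm by at most the $L^1$-norm of its Fourier transform, suitably normalized. Therefore $\|[X_j,Y_t^\flat]\|\leqslant C\eta R$. Writing $g$ as a Fourier integral, we deduce $\|[Y_t^\flat,g]\|\leqslant C\eta$.

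The kernel of $Y_t-Y_t^\flat$ is dominated by that of $Y_t$, and vanishes for $|x-x'|\leqslant2\eta R$. The support of $g$ meets at most $CR^2$ unit cubes. For $\eta R\geqslant2$, stationarity gives
\[
\E\big[\|[Y_t-Y_t^\flat,g]\|_2^2\big]\;\leqslant\;CR^2\sum_{|x|\geqslant\eta R}\E\big[\|\chi_xY_t\chi_0\|_2^2\big]\;.
\]

Choose $\eta$ small and then $R$ large, so that the deterministic contributions to \eqref{eq:split} add up to at most $\frac18$. By Jensen's inequality, the remaining contribution has second moment at most $CR^2(\Theta_T(\eta R)+\varpi(32/T))$. Chebyshev's inequality concludes the proof.
\qed

\begin{proposition}\label{prop:series}
One has $\sum_{j\in\N}\mathcal D(2^j)=+\infty$.
\end{proposition}

\proof
Assume that the series converges. Consider the parameters $R\in[2^j,2^{j+1}]$ and $|y|\leqslant1$. The corresponding family $\{g_{R,y}\}$ is connected, and has a $\frac18$-net in operator norm whose cardinality is bounded independently of $j$. Also $\mathcal D(R)\leqslant4\mathcal D(2^j)$ on this range. By Lemma \ref{lem:regular}, all the pairs in the net are regular outside an event of probability $C\mathcal D(2^j)$. In that case $\Ind(P_E,g_{R,y})$ is constant on the whole family, by Lemma \ref{lem:index} (i).

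Fix $E$. By the Borel--Cantelli lemma, almost surely the index takes a single value $k_E$ for all large $R$ and all $|y|\leqslant1$. Covariance under the magnetic translations shows that $k_E$ is invariant under the shifts of $\omega$. By ergodicity it is almost surely constant. Moreover, uniformly in $E$,
\[
\PP\big(\Ind(P_E,g_{2^j,0})\neq k_E\big)\;\leqslant\;C\sum_{i\geqslant j}\mathcal D(2^i)\;.
\]

Fix $R=2^j$ so large that this probability, and the one in Lemma \ref{lem:regular}, are at most $\frac1{10}$. Put $g:=g_{R,0}$. Then
\[
\E\big[\|(P_E-P_{E'})g\|_2^2\big]\;\leqslant\;CR^2\varpi(|E-E'|)\;.
\]
By Theorem \ref{theo:landau}, this tends to zero with $|E-E'|$. So for $E'$ close to $E$ one has $\|P_EgP_E-P_{E'}gP_{E'}\|\leqslant\frac14$ with probability at least $\frac9{10}$. With probability at least $\frac6{10}$, Lemma \ref{lem:index} (i) then gives
\[
k_E\;=\;\Ind(P_E,g)\;=\;\Ind(P_{E'},g)\;=\;k_{E'}\;.
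\]
Thus $E\mapsto k_E$ is constant on $\R$. However $P_E=0$ below the band and $P_E=Y$ above it. There $k_E$ equals $0$ and $-1$ respectively, which is a contradiction.
\qed

\proof[Proof of Theorem \ref{theo:deloc}]
Suppose that $\mathcal M_{n,2}(T_i)$ stays bounded along a sequence $T_i\to\infty$. Since $\varpi(32/T_i)\to0$, Fatou's lemma gives
\[
\sum_j\mathcal D(2^j)\;\leqslant\;\liminf_{i\to\infty}\sum_j4^j\,\Theta_{T_i}(\eta2^j)\;\leqslant\;C\liminf_{i\to\infty}\mathcal M_{n,2}(T_i)\;<\;+\infty\;.
\]
This contradicts Proposition \ref{prop:series}, and proves the first claim.

Now suppose that $\mathcal M_{n,p}(T)\leqslant C(\log T)^\alpha$ for large $T$, with $0\leqslant\alpha<\frac{p-2}8$. Choose $\kappa<\frac14$ and $\vartheta>0$ such that $\alpha(2+\vartheta)/\kappa<p-2$. In the definition of $\mathcal D(R)$ take $\log T=R^{(2+\vartheta)/\kappa}$. Markov's inequality and \eqref{eq:main} give
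\[
\mathcal D(R)\;\leqslant\;C\big(R^{2-p+\alpha(2+\vartheta)/\kappa}+R^{-\vartheta}\big)\;.
\]
This is summable over $R=2^j$, again contradicting Proposition \ref{prop:series}.
\qed

\appendix

\section{Technical results}

We give here the proofs of the two auxiliary lemmas used above.

\subsection{The coupling}\label{app:coupling}
We prove Lemma \ref{lem:coupling}. For probability measures $\PP'\ll\PP$ let
\[
\chi^2\;:=\;\int\dd\PP\;\Big(\frac{\dd\PP'}{\dd\PP}\Big)^2-1\;.
\]
Their total variation distance is at most $\min\{1,\sqrt{\chi^2}\}$, and $1+\chi^2$ is multiplicative under products. To obtain (i) it therefore suffices to show that $1+\chi^2\leqslant\exp(Cs^2L^d)$ for the variables that determine the potential on $\Lambda$.

In case (A), choose $t_-<t_+$ such that $\nu((-\infty,t_-])$ and $\nu([t_+,\infty))$ are both positive. Independently at each site $j$ with $\omega_j\leqslant t_-$, and with probability $s$, replace $\omega_j$ by a sample of $\nu$ conditioned on $[t_+,\infty)$. Let $\mathcal S$ be the set of modified sites. The new single-site law has density $1+O(s)$ with respect to $\nu$. Each site thus contributes a factor $1+O(s^2)$ to $1+\chi^2$, and at most $CL^d$ sites are relevant. The sites belong to $\mathcal S$ independently, with probability $s\,\nu((-\infty,t_-])$. This gives (iii), while (ii) and (iv) are immediate.

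In case (P), let $\mathcal S$ be an independent Poisson process of intensity $s$, and add its points to the impurities. In a region of volume $v$ one has $1+\chi^2=\exp(s^2v/\varrho)$, which gives (i). Properties (ii) and (iii) are immediate. A Poisson variable of mean at most $\varrho+1$ exceeds $c\log^2L$ with probability at most $\e^{-\log^2L}$, for $L$ large. A union bound over the unit cubes near $\Lambda$ gives (iv).\qed

\subsection{The local index}\label{app:index}
We prove Lemma \ref{lem:index}.

If $(P,g)$ is regular, then \eqref{eq:F} shows that $F$ has no spectrum in $(\frac18,\frac78)$. Hence $\frac12$ stays in the resolvent set along the segment from $F$ to $F':=e_\infty+P'g'P'$. By the Riesz formula, the trace defining the index is continuous along this segment. Being an integer, it is constant. This proves (i).

For (ii), consider $H_B+(1-s)v_-+sV$ with $s\in[0,1]$. By \eqref{eq:bands}, its projections $Y^{(s)}$ on $\mathcal B_n$ are given by the Riesz formula on a fixed contour. They are therefore norm continuous in $s$. From $[H_B,g]=-2\ii\nabla g\cdot K-\Delta g$ one gets $\|[Y^{(s)},g_{R,y}]\|\leqslant C/R$, uniformly in $s$ and $\omega$. For large $R$, part (i) then gives $\Ind(Y,g_{R,0})=\Ind(\Pi_n,g_{R,0})$.

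It remains to compute the last index. Let $P:=\Pi_n$, $g:=g_{R,0}$ and $D:=P^\perp gP$. The kernel of $P$ has Gaussian decay, so $\|D\|\leqslant C/R$ and $\|D\|_2\leqslant C$. For $t\in[0,1]$ one has
\[
\one_{(1/2,\infty)}(t)\;=\;t+(2t-1)(t-t^2)+O\big((t-t^2)^2\big)\;.
\]
Since $g$ is a traceless matrix, $\Tr(PgP)=0$. By \eqref{eq:F},
\[
\Ind(P,g)\;=\;\Tr\big((2F-1)(F-F^2)\big)+O(R^{-2})\;.
\]
Now $2F-1=\mathbf n_\infty\cdot\boldsymbol\sigma+2PgP$ and $F-F^2=Pg^2P-(PgP)^2$. The terms containing $g^2$ have zero trace, because $g^2$ is a scalar. The term $\Tr\big(\mathbf n_\infty\cdot\boldsymbol\sigma\,(PgP)^2\big)$ also vanishes, because the trace of $\sigma_i\sigma_j\sigma_k$ equals $2\ii\epsilon_{ijk}$ and is antisymmetric in $j,k$. What remains is
\[
-2\Tr(PgP)^3=-4\ii\iiint\dd x\dd y\dd z\;P(x,y)P(y,z)P(z,x)\det\big(\mathbf m(\tfrac xR),\mathbf m(\tfrac yR),\mathbf m(\tfrac zR)\big)\;.
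\]
The determinant vanishes unless $|x|\leqslant R$. By Taylor's formula it equals
\[
\frac1{R^2}\det(\mathbf m,\partial_1\mathbf m,\partial_2\mathbf m)\big(\tfrac xR\big)\;(y-x)\wedge(z-x)+O\Big(\frac{(1+|y-x|+|z-x|)^4}{R^3}\Big)\;.
\]
The product of the three kernels is translation invariant. Since $\mathbf n$ has degree one, $\int\det(\mathbf m,\partial_1\mathbf m,\partial_2\mathbf m)=\frac\pi2$. Thus
\[
\lim_{R\to\infty}\Ind(P,g_{R,0})\;=\;-2\pi\ii\iint\dd y\dd z\;P(0,y)P(y,z)P(z,0)\;y\wedge z\;.
\]
The double integral is the value at $(0,0)$ of the kernel of $[PX_1P,PX_2P]$. One has $PX_jP=G_jP$, where $G_1:=X_1+K_2/B$ and $G_2:=X_2-K_1/B$ commute with $P$ and satisfy $[G_1,G_2]=-\ii/B$. Since $P(0,0)=B/2\pi$, the integral equals $-\ii/2\pi$ and the limit is $-1$. The index is an integer, so it equals $-1$ for all large $R$.\qed

\end{document}
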